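\documentclass[10pt]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem*{Th*}{Theorem}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Coro}{Corollary}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\partial}
\newcommand{\Id}{{\rm Id}}
\DeclareMathOperator{\iso}{Iso}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Birkhoff coordinates and the Benjamin-Feir instability: sharp global results for the focusing NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
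\maketitle

\begin{abstract}
We prove that the focusing NLS equation on $\R/\Z$ has global real analytic Birkhoff coordinates on the ball
$\|u\|_{L^2}<\pi$ and on no larger ball. For data of any size in $L^2$ we prove that the Lyapunov exponent
is at most $2\|u\|_{L^2}^2$. Thus the threshold and the maximal growth rate of the Benjamin-Feir instability of
plane waves are sharp bounds for {\em all} periodic solutions.
\end{abstract}

\section{Introduction}\label{sec:introduction}
We start from the classical instability of a uniform wave train (\cite{BF,Za}). Consider the focusing nonlinear
Schr\"odinger (fNLS) equation
\begin{equation}\label{eq:nls}
i\p_t u=-\p_x^2u-2|u|^2u,\qquad x\in\T:=\R/\Z .
\end{equation}
By \cite{Bo} it defines a flow of real analytic maps $S_t$ on $L^2\equiv L^2(\T,\C)$, which conserves the
{\em mass} $\|u\|^2=\int_0^1|u|^2dx$. The instability of the solution with initial data $u$ is measured by its
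{\em Lyapunov exponent}
\[
\Lambda(u):=\limsup_{|t|\to\infty}\frac1{|t|}\log\|d_uS_t\|_{L^2\to L^2}.
\]
A {\em plane wave} is a function $ae^{2\pi ikx}$ with $a\in\C$, $k\in\Z$. Along a plane wave of mass $m$
the linearized equation reduces to one with constant coefficients, and its $n$-th pair of side bands
has the exponents $\pm4\pi n\sqrt{m-\pi^2n^2}$. This gives the following.

\begin{Th*}[Benjamin-Feir instability]
A plane wave of mass $m$ has the Lyapunov exponent
\[
\Lambda_{\rm pw}(m)=\max\big\{4\pi n\sqrt{m-\pi^2n^2}\,\big|\,n\in\Z_{\ge0},\ \pi^2n^2\le m\big\}.
\]
In particular, $\Lambda_{\rm pw}(m)>0$ if and only if $m>\pi^2$, and $\Lambda_{\rm pw}(m)\le2m$.
\end{Th*}

This instability limits what the Arnold-Liouville theorem can say about \eqref{eq:nls}.
The defocusing equation has Birkhoff coordinates, that is, Cartesian action-angle coordinates, on all of $L^2$ (\cite{GK}).
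For \eqref{eq:nls} such coordinates were constructed by Kappeler, Lohrmann, Topalov, and Zung on a neighborhood of zero
of unspecified size (\cite{KLTZ}), and by Kappeler and Topalov near each invariant torus with simple periodic spectrum
(\cite{KT}). Near certain plane waves, gauge invariant Birkhoff coordinates do not exist (\cite{KT3}).
These results are local, and they leave two global questions open. How large must a solution be before it can fail to
move on a stable invariant torus? And how unstable can a solution of given size be?

The purpose of this paper is to show that the answers are given by the two numbers $\pi^2$ and $2m$ of the linear
theory of plane waves.

We need some notation. We write $\langle u,v\rangle=\int_0^1u\bar v\,dx$ and regard $L^2$ as a real Hilbert space with the
symplectic form $\omega(v,v'):=2\im\int_0^1\bar vv'dx$. The Hamiltonian vector field $X_F$ of a function $F$ is defined by
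$\omega(X_F,\cdot)=dF$. Then \eqref{eq:nls} has the Hamiltonian
\[
\mathcal H_{NLS}(u)=\int_0^1\big(|\p_xu|^2-|u|^4\big)dx .
\]
The Fourier transform $u\mapsto(u_n)_{n\in\Z}$, $u_n:=\int_0^1ue^{2\pi inx}dx$, identifies $L^2$ with
$\ell^2\equiv\ell^2(\Z,\C)$ and the Sobolev space $H^k$ with the weighted sequence space $\h^k$.
We use it to transport $\omega$ to $\ell^2$. In either space, $B_r$ denotes the open ball of radius $r$ centered at zero.
Finally, $\iso(u)$ is the set of potentials whose Zakharov-Shabat operator has the same discriminant $\Delta$ as that of $u$
(see Section \ref{sec:setup}), and $\iso_o(u)$ is the connected component of $\iso(u)$ containing $u$.
Our first result is the following.

\begin{Th}\label{th:main}
There is a real analytic diffeomorphism
\[
\Phi:B_\pi\subseteq L^2\to B_\pi\subseteq\ell^2,\qquad u\mapsto\big(z_n(u)\big)_{n\in\Z},
\]
onto the ball $B_\pi$, with these properties:
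\begin{itemize}
\item[(NF1)] $\Phi$ is canonical, $\|\Phi(u)\|=\|u\|$, and $d_0\Phi$ is the Fourier transform.
\item[(NF2)] For each integer $k\ge1$, $\Phi$ restricts to a real analytic diffeomorphism from $B_\pi\cap H^k$ onto
$B_\pi\cap\h^k$.
\item[(NF3)] The functions $\mathcal H_{NLS}\circ\Phi^{-1}$ and $\Delta(\lambda,\cdot)\circ\Phi^{-1}$, $\lambda\in\C$,
depend on the actions $|z_n|^2$, $n\in\Z$, alone.
\end{itemize}
The statement is false if $\pi$ is replaced by any larger number.
\end{Th}

\begin{Coro}\label{coro:main}
Let $k\in\Z_{\ge0}$ and let $u\in H^k$ satisfy $\|u\|<\pi$.
\begin{itemize}
\item[(i)] $\Phi$ maps $\iso_o(u)$ onto the torus $\{z\,|\,|z_n|=|z_n(u)|\ \forall n\in\Z\}$.
\item[(ii)] The solution $t\mapsto S_tu$ is almost periodic with values in $H^k$.
\item[(iii)] For each $\varepsilon>0$ there is $\delta>0$ so that a solution which starts within $H^k$-distance $\delta$ of
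$\iso_o(u)$ stays within $H^k$-distance $\varepsilon$ of it for all $t\in\R$.
\item[(iv)] $\|d_uS_t\|_{L^2\to L^2}\le C(u)(1+|t|)$ for all $t\in\R$.
\end{itemize}
\end{Coro}

The second result has no restriction on the size of the data. Define the continuous nondecreasing function
\[
\beta(m):=\begin{cases}0,&0\le m\le\pi^2,\\ 4\pi\sqrt{m-\pi^2},&\pi^2\le m\le2\pi^2,\\ 2m,&m\ge2\pi^2.\end{cases}
\]

\begin{Th}\label{th:lyapunov}
\begin{itemize}
\item[(i)] For every $u\in L^2$,
\[
\Lambda(u)\le\beta(\|u\|^2)\le2\|u\|^2 .
\]
If $\Lambda(u)=\beta(\|u\|^2)>0$, then $\iso(u)$ contains a plane wave.
\item[(ii)] Let $K\subseteq L^2$ be a compact set on which the mass is at most $m$. For each $\varepsilon>0$ there is $C>0$ so that
\[
\|S_tu-S_tv\|\le Ce^{(\beta(m)+\varepsilon)|t|}\|u-v\|\qquad\forall u,v\in K,\ t\in\R .
\]
\end{itemize}
\end{Th}

\begin{Rem}\label{rem:sharp}
\begin{itemize}
\item[(i)] One has $\beta(m)=\Lambda_{\rm pw}(m)$ for all $m\le2\pi^2$ and for $m=2\pi^2n^2$, $n\ge1$. For these masses the plane wave
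is the most unstable solution. For every other mass, $0<\beta(m)-\Lambda_{\rm pw}(m)\le2\pi^2$. Indeed,
$2m-4\pi n\sqrt{m-\pi^2n^2}=2\big(\pi n-\sqrt{m-\pi^2n^2}\big)^2$, and one can take $n$ with
$n^2+(n-1)^2\le m/\pi^2\le n^2+(n+1)^2$. We do not know whether $\beta$ can be replaced by $\Lambda_{\rm pw}$ for these masses.
\item[(ii)] For solutions of period $L$, scaling turns the threshold into $L\int_0^L|u|^2dx<\pi^2$ and gives
$\Lambda(u)\le\frac2L\int_0^L|u|^2dx$. The latter bound is twice the mean intensity. It is unchanged when $L$ is replaced by a
multiple of $L$, so it covers all subharmonic perturbations as well.
\end{itemize}
\end{Rem}

\noindent{\em Method of proof:} There are four ingredients.

\medskip

(1) Closed curves: The obstruction to Birkhoff coordinates comes from non-real multiple periodic eigenvalues and from real ones of
multiplicity greater than two. To each of them we attach a closed curve in $\R^3$ of total curvature $2\int_0^1|q|dx$.
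Here $q=u+w$ is the midpoint of $u$ and a B\"acklund-Darboux transform $u+2w$ of $u$, and $\|u\|^2=\|q\|^2+\|w\|^2$.
Fenchel's inequality gives $\|q\|\ge\pi$, which is the threshold. The growth rate produced by the eigenvalue is bounded by
$4\|q\|\|w\|$, which gives $\beta$.

\medskip

(2) Global actions: By (1), the actions defined near zero by contour integrals continue analytically to all of $B_\pi$.
We show directly that their flows are $2\pi$-periodic.

\medskip

(3) An invariant Liouville field: We construct no angles and use neither normalized differentials nor Dirichlet eigenvalues.
Instead we average the radial vector field over the infinite dimensional torus generated by the actions.
The Birkhoff map is the map that linearizes the averaged field. This yields a global Arnold-Liouville theorem on Hilbert balls,
Theorem \ref{th:abstract}, in which the fNLS equation plays no role.

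\medskip

(4) Location of the unstable directions: A positive Lyapunov exponent yields a solution of the linearized equation that decays
exponentially in the past. We show that it must change a jet of the Floquet matrix at a multiple eigenvalue, where (1) limits its rate.

\medskip

\noindent{\em Additional comments:} Theorem \ref{th:main} makes no assumption on the spectrum, so it includes tori of every finite and
infinite dimension. It does not contain the theorem of \cite{KT}, which covers tori of any size with simple spectrum.
The normal form theorems of \cite{GK,KLTZ,KT} are not used in our proofs.

\medskip

\noindent{\em Related work:} The link between non-real double eigenvalues, instabilities, and homoclinic orbits was developed in
\cite{EFM,LM,MO}. Growth rates for explicit families of solutions are computed in \cite{DS,Pe}, and the dynamics near an unstable plane wave is
studied in \cite{GSa}. The description of real eigenvalues of higher multiplicity by closed space curves is due to Grinevich and Schmidt
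\cite{GS}. On the line, the sharp $L^1$ threshold for the existence of eigenvalues was found by Klaus and Shaw \cite{KS}.
The contour formula for the actions goes back to \cite{FM,MV}, and the idea of continuing them from a neighborhood of zero is taken from \cite{KT}.
Our proof of periodicity adapts the factorization method of \cite{RS}.
Local Birkhoff coordinates in infinite dimensions were obtained without angles by Kuksin and Perelman \cite{KP}.
In finite dimensions, Karshon and Ziltener \cite{KZ} linearize Hamiltonian actions with proper momentum map by means of an invariant Liouville
field, and Theorem \ref{th:abstract} is an infinite dimensional counterpart of their result.
Lemma \ref{lem:completeness} is a variant of the completeness of squared eigenfunctions (\cite{Ka}).

\medskip

\noindent{\em Organization of the paper:} Section \ref{sec:setup} collects the known results that we use.
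Section \ref{sec:curves} contains the estimates for multiple eigenvalues. The actions are constructed in Section \ref{sec:actions}
and the Birkhoff map in Section \ref{sec:birkhoff}. Theorem \ref{th:main} and Corollary \ref{coro:main} are proved in
Section \ref{sec:proof1}, and Theorem \ref{th:lyapunov} in Section \ref{sec:proof2}.

\section{Setup}\label{sec:setup}
The Lax pair of \eqref{eq:nls} (\cite{ZS}) consists of the equations $\p_x\psi=U\psi$ and $\p_t\psi=V\psi$, where
$\sigma_3={\rm diag}(1,-1)$ and
\[
U=-i\lambda\sigma_3+Q(u),\quad Q(u)=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix},\quad
V=2\lambda U+i\begin{pmatrix}|u|^2&\p_xu\\ \p_x\bar u&-|u|^2\end{pmatrix}.
\]
Let $M(x,\lambda,u)$ be the fundamental solution of $\p_x\psi=U\psi$ with $M(0,\lambda,u)=\Id$. Set
\[
\mathcal M:=M(1,\lambda,u),\qquad\Delta:=\tr\mathcal M,\qquad f:=\Delta/2,\qquad N:=\mathcal M-f\,\Id .
\]
Since $\det\mathcal M=1$, we have $\det N=1-f^2$. The matrix $N(x):=M(x)NM(x)^{-1}$ is the matrix $N$ of the translate $u(\cdot+x)$.
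It is periodic in $x$ and satisfies $\p_xN(x)=[U,N(x)]$. A dot denotes $\p_\lambda$. Variation of constants gives
\begin{equation}\label{eq:variation}
\mathcal M^{-1}\dot{\mathcal M}=-i\int_0^1M(x)^{-1}\sigma_3M(x)\,dx,\qquad d_u\Delta(v)=\int_0^1\tr\big(N(x)Q(v)\big)dx .
\end{equation}
Replacing $\bar u$ by an independent function, one obtains the complexification $L^2_c$ of $L^2$. The matrix $\mathcal M$ is analytic on
$\C\times L^2_c$.

\medskip

\noindent{\em Periodic spectrum:} The {\em periodic eigenvalues} of $u$ are the zeros of $1-f^2$, counted with multiplicity.
The following facts are proved in \cite{GK}; see also \cite[Section 2]{KT}.

\begin{Lem}\label{lem:counting}
Let $u\in L^2$.
\begin{itemize}
\item[(i)] If $u_j\to u$ weakly, then $\mathcal M(\cdot,u_j)\to\mathcal M(\cdot,u)$ locally uniformly on $\C$.
\item[(ii)] For each $\varepsilon>0$ there are a neighborhood of $u$ in $L^2_c$ and $r>0$ so that on this neighborhood
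$|\mathcal M-e^{-i\lambda\sigma_3}|\le\varepsilon e^{|\im\lambda|}$ for $|\lambda|\ge r$.
\item[(iii)] There are a neighborhood of $u$ in $L^2_c$ and $R\in\Z_{\ge0}$ so that on this neighborhood the periodic spectrum consists of
$4R+2$ eigenvalues in the disk $|\lambda|<(R+\frac12)\pi$ and, for each $|n|>R$, of two eigenvalues $\lambda_n^\pm$ in the disk
$|\lambda-n\pi|<\pi/6$. The sum $\sum_{|n|>R}|\lambda_n^+-\lambda_n^-|^2$ is bounded on the neighborhood.
\end{itemize}
\end{Lem}

For $u\in L^2$ and real $\lambda$ the matrix $M(x)$ is unitary. Hence $f$ is real on $\R$, the periodic spectrum is invariant under
complex conjugation, and
\begin{equation}\label{eq:squares}
1-f^2=|N_{11}|^2+|N_{12}|^2\qquad\forall\lambda\in\R .
\end{equation}
In particular, real periodic eigenvalues have even multiplicity. The next definition follows \cite{KLT}.

\begin{Def}
A potential $u\in L^2$ is {\em standard} if its non-real periodic eigenvalues are simple and its real ones are double.
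\end{Def}

By Lemma \ref{lem:counting} (iii) and the symmetry, any $u\in L^2$ has at most finitely many non-real multiple eigenvalues.

\medskip

\noindent{\em Isospectral sets:} The discriminant is invariant under translations and under $u\mapsto e^{i\alpha}u$.
It determines the mass (cf. \cite[Section 7]{KT}), since the Neumann series for $\mathcal M$ gives
$e^{-y}\Delta(iy)=1-\|u\|^2/(2y)+o(1/y)$ as $y\to+\infty$. It follows that
\begin{equation}\label{eq:saturation}
\iso(K):=\bigcup_{u\in K}\iso(u)\quad\text{is compact for every compact }K\subseteq L^2 .
\end{equation}
Indeed, let $v_j\in\iso(u_j)$ with $u_j\to u\in K$. A subsequence of $(v_j)$ has a weak limit $v$, and $v\in\iso(u)$ by
Lemma \ref{lem:counting} (i). As $\|v_j\|=\|u_j\|\to\|u\|=\|v\|$, the convergence is strong.

\medskip

\noindent{\em The flow:} By \cite{Bo}, the map $(t,u)\mapsto S_tu$ is continuous on $\R\times L^2$, each $S_t$ is real analytic,
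$\|d_uS_t\|$ is bounded on bounded subsets of $\R\times L^2$, and smooth data give smooth solutions.
The maps $S_t$ preserve $\omega$ and $\Delta$; this is classical for smooth data and extends by density.

\medskip

\noindent{\em Lyapunov exponents:} Let $S$ be a homeomorphism of a compact metric space $K$, and let $\mathcal A$ be a norm continuous map from $K$
to the invertible operators on a separable Hilbert space. Denote by $\mathcal A^n(u)$, $n\in\Z$, the cocycle it generates.
For an ergodic $S$-invariant probability measure $\mu$ put $\Lambda_\mu:=\lim_{n\to+\infty}\frac1n\int\log\|\mathcal A^n\|d\mu$.

\begin{Th}\label{th:ergodic}
\begin{itemize}
\item[(i)] {\rm(\cite{Sc,SS})} $\lim_{n\to+\infty}\frac1n\log\max_K\|\mathcal A^n\|=\sup_\mu\Lambda_\mu$.
\item[(ii)] {\rm(\cite{Th,LL}; see also \cite{FLQ})} Assume that each $\mathcal A(u)$ is the sum of an isometry and a compact operator, and that
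$\Lambda_\mu>0$. Then for $\mu$-almost every $u$ the space splits as $\mathcal E(u)\oplus\mathcal F(u)$, where $0<\dim\mathcal E(u)<\infty$,
\[
\lim_{n\to\pm\infty}\tfrac1n\log\|\mathcal A^n(u)v\|=\Lambda_\mu\qquad\forall v\in\mathcal E(u)\setminus\{0\},
\]
and $\mathcal F(u)$ is the {\em closed} subspace of all $v$ with $\limsup_{n\to+\infty}\frac1n\log\|\mathcal A^n(u)v\|<\Lambda_\mu$.
\end{itemize}
\end{Th}

Item (ii) is the multiplicative ergodic theorem for quasi-compact cocycles. Our hypothesis makes the index of compactness at most zero, hence smaller than $\Lambda_\mu$.

\section{Multiple eigenvalues and closed curves}\label{sec:curves}
Throughout this Section $u\in L^2$, $\lambda=\xi+i\eta$, and a prime denotes $\p_x$. To a nonzero solution $\psi$ of $\psi'=U\psi$ we associate
\begin{equation}\label{eq:defs}
\rho:=|\psi|^2,\quad\nu:=\frac{|\psi_1|^2-|\psi_2|^2}\rho,\quad w:=\frac{2\eta\,\psi_1\bar\psi_2}\rho,\quad q:=u+w,\quad
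T:=\Big(\frac{2\psi_1\psi_2}\rho,\nu\Big).
\end{equation}
Thus $T$ is a unit vector in $\C\times\R=\R^3$, and $|w|^2=\eta^2(1-\nu^2)$.

\begin{Lem}\label{lem:identities}
Almost everywhere,
\[
\rho'=2\eta\nu\rho,\qquad\eta\nu'=2\re(q\bar w),\qquad w'=-2i\xi w-2\eta\nu q,\qquad|T'|=2|q| .
\]
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:identities}]
The Hermitian part of $U$ is $\eta\sigma_3$, which gives the first identity. Put $\chi:=\psi/\sqrt\rho$. Since $1-\nu=2|\chi_2|^2$ and
$1+\nu=2|\chi_1|^2$,
\[
\chi_1'=-i\xi\chi_1+q\chi_2,\qquad\chi_2'=i\xi\chi_2-\bar q\chi_1 .
\]
With $\zeta:=q\bar\chi_1\chi_2$ we obtain
\[
\nu'=4\re\zeta,\qquad(\chi_1\bar\chi_2)'=-2i\xi\chi_1\bar\chi_2-\nu q,\qquad(2\chi_1\chi_2)'=2(q\chi_2^2-\bar q\chi_1^2).
\]
The second and the third identity follow, and
\[
|T'|^2=4|q|^2\big(|\chi_1|^4+|\chi_2|^4\big)-8\re(\zeta^2)+16(\re\zeta)^2=4|q|^2\big(|\chi_1|^2+|\chi_2|^2\big)^2=4|q|^2 .\qedhere
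\]
\end{proof}

We call a nonzero solution $\psi$ a {\em null eigenfunction} if $\psi(1)=\pm\psi(0)$ and $\int_0^1\psi_1\psi_2\,dx=0$.

\begin{Lem}\label{lem:null}
Every multiple periodic eigenvalue $\lambda$ has a null eigenfunction. If $\mathcal M(\lambda)=\pm\Id$, then $M(x)e$ is a null eigenfunction
if and only if $e$ is an eigenvector of $\dot{\mathcal M}(\lambda)$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:null}]
Let $A:=\mathcal M^{-1}\dot{\mathcal M}$ and $\psi=M(x)e$. By \eqref{eq:variation} and $\det M(x)=1$,
\[
\det(e,Ae)=\int_0^1\det(\psi,-i\sigma_3\psi)\,dx=2i\int_0^1\psi_1\psi_2\,dx .
\]
This settles the case $\mathcal M=\pm\Id$. Otherwise $\mathcal M=\pm\Id+N$ with $N\ne0$ nilpotent. Let $e$ span the kernel of $N$.
As $\lambda$ is multiple and $\tr A=0$, we have $0=\dot\Delta=\tr(NA)$. In a basis with first vector $e$ this says that $A_{21}=0$.
Hence $\det(e,Ae)=0$.
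\end{proof}

The next Proposition is the source of both sharp constants.

\begin{Prop}\label{prop:fenchel}
Let $\psi$ be a null eigenfunction for a non-real eigenvalue of $u$. Then
\[
\int_0^1\nu\,dx=0,\qquad\|u\|^2=\|q\|^2+\|w\|^2,\qquad\|q\|\ge\pi,\qquad w\not\equiv0 .
\]
In particular $\|u\|>\pi$. Moreover,
\begin{equation}\label{eq:rate}
4|\im\langle u,w\rangle|\le\beta(\|u\|^2),
\end{equation}
and equality is possible only if $u$ is a plane wave.
\end{Prop}

\begin{proof}[Proof of Proposition \ref{prop:fenchel}]
All the functions in \eqref{eq:defs} have period one. We integrate $(\log\rho)'$, $\rho'$, and $\nu'$ over a period.
Since $\eta\ne0$, Lemma \ref{lem:identities} gives
\[
\int_0^1\nu\,dx=0,\qquad\int_0^1\rho\nu\,dx=0,\qquad\re\langle q,w\rangle=0 .
\]
By the first identity $\nu$ has a zero, and there $|w|=|\eta|\ne0$. By the third, $\|u\|^2=\|q-w\|^2=\|q\|^2+\|w\|^2$.
The second identity and $\int_0^1\psi_1\psi_2\,dx=0$ together say that
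\begin{equation}\label{eq:closed}
\int_0^1\rho\,T\,dx=0 .
\end{equation}
So $T$ is the unit tangent of a closed space curve. By Fenchel's inequality (\cite{Fe}) the closed spherical curve $T$ has length at least $2\pi$.
We recall the argument (cf. \cite{Ho}), which requires only absolute continuity. Suppose that the length is less than $2\pi$, and let $T_0,T_1$ divide the
curve into two arcs of equal length. The spherical distances $d_0,d_1$ from any $T(x)$ to $T_0,T_1$ then satisfy $d_0+d_1<\pi$.
Hence $T(x)\cdot(T_0+T_1)=\cos d_0+\cos d_1>0$ for all $x$, which contradicts \eqref{eq:closed}. Therefore
\[
\|q\|\ge\int_0^1|q|\,dx=\frac12\int_0^1|T'|\,dx\ge\pi .
\]
Next, $|\im\langle u,w\rangle|=|\langle q,w\rangle|\le\|q\|\|w\|$. The maximum of $4ab$ under the constraints $a^2+b^2=m$ and $a\ge\pi$ is $\beta(m)$.
This proves \eqref{eq:rate}. If equality holds, then $q=icw$ for a real constant $c$. Lemma \ref{lem:identities} gives $\nu'=0$, so that
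$\nu\equiv0$ and $w'=-2i\xi w$. Hence $u=(ic-1)w$ is a plane wave.
\end{proof}

\begin{Th}\label{th:standard}
Every $u\in L^2$ with $\|u\|\le\pi$ is standard, except for the plane waves of norm $\pi$.
\end{Th}

\begin{proof}[Proof of Theorem \ref{th:standard}]
Non-real multiple eigenvalues are excluded by Lemma \ref{lem:null} and Proposition \ref{prop:fenchel}.
Let $\xi$ be a real eigenvalue of multiplicity greater than two. By \eqref{eq:squares}, $\mathcal M(\xi)=\pm\Id$ and $\dot{\mathcal M}(\xi)=0$.
Hence $G(x):=M(x)^{-1}\sigma_3M(x)$ is periodic and, by \eqref{eq:variation}, has mean zero. Since $G'=M^{-1}[\sigma_3,Q]M$ and $M$ is unitary,
$|G'|=2|u||G|$ in the Hilbert-Schmidt norm, and $|G|$ is constant. Wirtinger's inequality gives $\|u\|\ge\pi$.
If equality holds, then $G''=-4\pi^2G$. In that case $u$ is smooth, and the off-diagonal part of $MG''M^{-1}=-4\pi^2\sigma_3$ reads $u'=-2i\xi u$.
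Conversely, a plane wave $ae^{2\pi ikx}$ with $|a|=\pi$ has $1-f^2=\sin^2\sqrt{(\lambda+k\pi)^2+\pi^2}$, which has a zero of order four.
\end{proof}

\section{Actions on the ball $B_\pi$}\label{sec:actions}
By a {\em contour} we mean a smooth, counterclockwise oriented Jordan curve that is symmetric with respect to the real axis.
Let $u_*$ be standard and choose $R$ as in Lemma \ref{lem:counting} (iii). Inside the disk $|\lambda|<(R+\frac12)\pi$, join the eigenvalues in the open upper
half plane to the real axis by disjoint arcs that avoid the real eigenvalues. Surround each arc together with its mirror image, and each real eigenvalue,
by a thin contour. We obtain contours $\Gamma_n$, $n\in\Z$, and a ball $O_c\subseteq L^2_c$ centered at $u_*$ with the following properties.
\begin{itemize}
\item[(C1)] The $\Gamma_n$ bound disjoint closed domains, and $\Gamma_n=\{|\lambda-n\pi|=\pi/4\}$ for large $|n|$.
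\item[(C2)] For $u\in O_c$, each $\Gamma_n$ encloses exactly two periodic eigenvalues, and there are no others.
\item[(C3)] Lemma \ref{lem:counting} (ii), with $\varepsilon=1/100$, and Lemma \ref{lem:counting} (iii) hold on $O_c$.
\end{itemize}
We call the ball $O:=O_c\cap L^2$, equipped with such contours, {\em admissible}. By (C2), $1-f^2$ has an analytic square root $s$ near
$\Gamma_n\times O_c$. For large $|n|$ we take the one close to $\sin\lambda$; for the other $n$ the sign is arbitrary. Define
\begin{equation}\label{eq:action}
J_n^O(u):=\frac1{\pi i}\oint_{\Gamma_n}\frac{\lambda\dot f}s\,d\lambda .
\end{equation}
For $u\in O$, $s$ is real at the two real points of $\Gamma_n$, so $s(\bar\lambda)=\overline{s(\lambda)}$ on $\Gamma_n$.
If $\Gamma_n^+$ is the upper half of $\Gamma_n$, then
\begin{equation}\label{eq:half}
J_n^O(u)=\frac2\pi\im\int_{\Gamma_n^+}\frac{\lambda\dot f}s\,d\lambda\in\R .
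\end{equation}
Since $d_u(\dot f/s)=\p_\lambda(d_uf/s)$, an integration by parts gives
\begin{equation}\label{eq:dJ}
d_uJ_n^O=-\frac1{2\pi i}\oint_{\Gamma_n}\frac{d_u\Delta}s\,d\lambda .
\end{equation}
We denote by $O_0\subseteq B_\pi$ a small admissible ball centered at zero for which all $\Gamma_n$ are the circles in (C1) and
$s=\sin\lambda$ at $u=0$.

\begin{Lem}\label{lem:ell1}
For any admissible $O$, the map $(J_n^O)_{n\in\Z}:O\to\ell^1(\Z,\R)$ is real analytic. Furthermore, $J_n^{O_0}(u)=|u_n|^2+O(\|u\|^4)$ for each $n$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:ell1}]
Let $u\in O_c$ and let $|n|$ be large. On the disk $|\lambda-n\pi|\le\pi/4$ the function $(-1)^nf$ takes values in a fixed compact subset of the right half plane.
In this half plane $\arccos^2$ is holomorphic, and its only zero is a simple one at $1$. Hence $p:=\arccos((-1)^nf)$ has a holomorphic branch on the disk
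with the segment $[\lambda_n^-,\lambda_n^+]$ removed, and $\dot f/s=\pm\dot p$ on $\Gamma_n$. By the maximum principle,
$|p|^2\le C|\lambda-\lambda_n^+||\lambda-\lambda_n^-|$ on the disk, with $C$ independent of $n$ and $u$.
Integrating by parts and shrinking the contour to the segment, we get
\[
|J_n^O|=\frac1\pi\Big|\oint_{\Gamma_n}p\,d\lambda\Big|\le C'|\lambda_n^+-\lambda_n^-|^2 .
\]
So $(J_n^O)$ is a locally bounded map $O_c\to\ell^1(\Z,\C)$ with analytic components. Hence it is analytic.

The function $f$ is even in $u$, so $f=\cos\lambda+f_2+O(\|u\|^4)$ with $f_2$ quadratic in $u$. By \eqref{eq:dJ} and $J_n^{O_0}(0)=0$,
up to errors $O(\|u\|^4)$,
\[
J_n^{O_0}=-\frac1{\pi i}\oint_{\Gamma_n}\frac{f_2}{\sin\lambda}\,d\lambda=-2(-1)^nf_2(n\pi)=1-f(n\pi)^2 .
\]
It remains to use \eqref{eq:squares} together with $N_{11}(n\pi)=O(\|u\|^2)$ and $N_{12}(n\pi)=(-1)^nu_n+O(\|u\|^3)$.
\end{proof}

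\begin{Lem}\label{lem:periodic}
For any admissible $O$, the Hamiltonian vector field of $J_n^O$ preserves $\Delta$. There is $\delta>0$ so that for all $n\in\Z$
the flow of $J_n^{O_0}$ is $2\pi$-periodic on $B_\delta$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:periodic}]
Write $J$ and $\Gamma$ for $J_n^O$ and $\Gamma_n$. For $\mu$ near $\Gamma$ put $P(x,\mu):=N(x,\mu)/s(\mu)$, so that $P^2=-\Id$. Let
\[
E(x):=\frac1{2\pi i}\oint_\Gamma P(x,\mu)\,d\mu,\qquad A(x,\lambda):=\frac1{4\pi i}\oint_\Gamma\frac{P(x,\mu)}{\mu-\lambda}\,d\mu .
\]
By \eqref{eq:variation} and \eqref{eq:dJ}, $dJ(v)=\int_0^1(E_{12}\bar v-E_{21}v)\,dx$. As $J$ is real, $E_{21}=-\overline{E_{12}}$ and $X_J=-iE_{12}$.
Using $U(\mu)-U(\lambda)=-i(\mu-\lambda)\sigma_3$, we find
\[
\p_xA-[U(\lambda),A]=-\tfrac i2[\sigma_3,E]=Q(X_J).
\]
Therefore, along the flow of $X_J$, $\p_tM(x)=A(x)M(x)-M(x)A(0)$. Since $A$ is periodic in $x$, $\Delta$ is conserved and
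\begin{equation}\label{eq:lax}
\p_tN(x,\lambda)=[A(x,\lambda),N(x,\lambda)].
\end{equation}

Now let $O=O_0$. By Lemma \ref{lem:ell1}, on a small ball $B_\delta$ independent of $n$ the field $X_J$ is bounded and Lipschitz.
It preserves the norm, so its flow $u(t)$ is complete there. Fix $x$. Denote by $A_+$ and $A_-$ the restrictions of $A(x,\cdot)$ to the interior and the
exterior of $\Gamma$. Both extend holomorphically across $\Gamma$, where $A_+-A_-=P/2$, and $A_-\to0$ as $\lambda\to\infty$.
Solve $\p_tg_\pm=A_\pm g_\pm$ with $g_\pm|_{t=0}=\Id$. On $\Gamma$, \eqref{eq:lax} gives $P=g_-P_0\,g_-^{-1}$, where $P_0:=P|_{t=0}$. Hence
\[
\p_t(g_-^{-1}g_+)=\tfrac12g_-^{-1}Pg_+=\tfrac12P_0\,g_-^{-1}g_+ .
\]
At $t=2\pi$ we get $g_-^{-1}g_+=\exp(\pi P_0)=-\Id$. Thus $g_-$ and $-g_+$ fit together to an entire function that tends to $\Id$ at infinity,
and so $g_-=\Id$. By \eqref{eq:lax}, $u(2\pi)$ and $u(0)$ have the same matrix $N(x,\lambda)$ for all $x$ and $\lambda$.
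From $\p_xN=[U,N]$ we conclude that for almost every $x$, $[Q(u(2\pi)-u(0)),N(x,\lambda)]=0$ for all $\lambda$.
The upper right entry of this commutator is $-2(u(2\pi)-u(0))N_{11}(x,\lambda)$, and $N_{11}(x,\cdot)\not\equiv0$ by
Lemma \ref{lem:counting} (ii). Hence $u(2\pi)=u(0)$.
\end{proof}

The individual functions \eqref{eq:action} depend on the choice of contours, but their span does not.

\begin{Lem}\label{lem:overlap}
Let $O$ and $O'$ be admissible balls that intersect. On $O\cap O'$, each $J_n^{O'}$ is a finite linear combination of the $J_k^O$ with constant
coefficients, and $J_n^{O'}=J_n^O$ for large $|n|$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:overlap}]
Choose $R$ so large that the two systems have the same contours and roots for $|n|>R$, while their other contours lie in the disk
$|\lambda|<(R+\frac12)\pi$. Let $|n|\le R$ and $u\in O\cap O'$. By (C2), $u$ is standard.
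Denote by $\Sigma$ the closed upper half of the disk with the non-real eigenvalues of $u$ removed.
The two branches of the form $\lambda\dot f\,d\lambda/\sqrt{1-f^2}$ are holomorphic at the real eigenvalues, because these are double.
So they continue along every path in $\Sigma$. They are real on the diameter of $\Sigma$, where we fix one of them.

For a path $c$ in $\Sigma$ with end points on the diameter, let $h(c)$ be the imaginary part of the integral of this branch, continued along $c$.
The number $h(c)$ does not change under homotopies that keep the end points on the diameter. Thus $h$ is a function on the fundamental group of $\Sigma$,
and $h(cc')=h(c)\pm h(c')$. The arcs $\Gamma_k^+$, $|k|\le R$, of $O$ generate this group, since they cut off disjoint regions which contain at most one
puncture each and together contain all punctures. By \eqref{eq:half},
\[
J_n^{O'}(u)=\sum_{|k|\le R}a_kJ_k^O(u)\quad\text{for some }(a_k)\in\Z^{2R+1}.
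\]
The coefficients may depend on $u$, but there are only countably many choices. By Baire's theorem one such relation holds on a nonempty open set.
By analyticity it holds on the convex set $O\cap O'$.
\end{proof}

\begin{Prop}\label{prop:actions}
The functions $J_n^{O_0}$ extend to a real analytic map $J=(J_n)_{n\in\Z}:B_\pi\to\ell^1(\Z,\R)$.
Near each point, $J_n$ is a finite linear combination of integrals \eqref{eq:action}.
Each $J_n$ is weakly sequentially continuous on the closed balls $\overline{B_r}$, $r<\pi$.
\end{Prop}

\begin{proof}[Proof of Proposition \ref{prop:actions}]
By Theorem \ref{th:standard}, $B_\pi$ is a union of admissible balls. By Lemma \ref{lem:overlap}, $J_n^{O_0}$ continues analytically along every path
in $B_\pi$, as a finite linear combination of integrals \eqref{eq:action}. Since $B_\pi$ is simply connected, the continuation $J_n$ is single valued.
Any admissible $O\subseteq B_\pi$ is reached from $O_0$ by a finite chain of admissible balls. Hence $J_n=J_n^O$ on $O$ for all but finitely many $n$,
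and $J$ is analytic with values in $\ell^1$ by Lemma \ref{lem:ell1}.

Let $u_j\to u$ weakly in $\overline{B_r}$. Near $u$ we have $J_n=F$, where $F$ is a combination of integrals \eqref{eq:action} over finitely many contours.
The same integrals define $F$ as an analytic function on the open set $\mathcal W$ of all $v$ for which
$|f(\lambda,v)^2-f(\lambda,u)^2|<\frac12|1-f(\lambda,u)^2|$ on these contours. Any sequence $v_j\in[u,u_j]$ tends weakly to $u$.
So by Lemma \ref{lem:counting} (i), the whole segment $[u,u_j]$ lies in $\mathcal W\cap B_\pi$ for large $j$.
By the identity theorem $J_n(u_j)=F(u_j)$, and $F(u_j)\to F(u)=J_n(u)$.
\end{proof}

\section{The Liouville field and the Birkhoff map}\label{sec:birkhoff}
In this Section we show that actions with the properties just established determine global Birkhoff coordinates.

\begin{Th}\label{th:abstract}
Let $0<r\le\infty$, and let $J=(J_n)_{n\in\Z}:B_r\subseteq\ell^2\to\ell^1(\Z,\R)$ be real analytic. Assume that for all $n,k\in\Z$:
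\begin{itemize}
\item[(A1)] $J_n(z)=|z_n|^2+O(\|z\|^3)$ as $z\to0$;
\item[(A2)] $J_n$ Poisson commutes with $J_k$ and with $\|z\|^2$;
\item[(A3)] the flow of $X_{J_n}$ is $2\pi$-periodic on a ball $B_\delta$ independent of $n$;
\item[(A4)] $J_n$ is weakly sequentially continuous on $\overline{B_{r'}}$ for each $r'<r$.
\end{itemize}
Then there is a canonical real analytic diffeomorphism $\Phi$ of $B_r$ onto itself with
\[
J_n(z)=|\Phi(z)_n|^2,\qquad\|\Phi(z)\|=\|z\|,\qquad d_0\Phi=\Id .
\]
It commutes with every unitary operator $\tau$ that satisfies $J\circ\tau=J$.
\end{Th}

For $\theta\in\ell^\infty(\Z,\R)$ let $X_\theta$ be the Hamiltonian vector field of $\sum_n\theta_nJ_n$, and let $g_\theta$ be its time one map.
By (A2) these fields commute and preserve $J$ and the norm. Let $\theta$ range over a cube $[-a,a]^\Z$, with the product topology.
Every point of $B_r$ has a complex neighborhood on which the $X_\theta$ are holomorphic, bounded, and Lipschitz, uniformly in $\theta$.
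For $z$ in this neighborhood the operator $d_zJ$ is compact, because its domain is reflexive and weakly convergent sequences in $\ell^1$ converge in norm.
Hence $\sum_{|n|>R}|d_zJ_n(v)|\to0$ as $R\to\infty$, uniformly for $\|v\|\le1$, and $\theta\mapsto X_\theta(z)$ is continuous.
Gronwall's inequality now gives the following statement.
\begin{itemize}
\item[(G)] If the trajectories of all $X_\theta$ through a point $z$ stay in one compact subset of $B_r$, then on some complex ball around $z$ the maps
$g_\theta$, $\theta\in[-a,a]^\Z$, are holomorphic, uniformly bounded, and pointwise continuous in $\theta$.
\end{itemize}
By (A1), $X_\theta(0)=0$, so (G) applies at $z=0$.

\begin{Lem}\label{lem:torus}
Under the assumptions of Theorem \ref{th:abstract}:
\begin{itemize}
\item[(i)] $\sum_nJ_n(z)=\|z\|^2$ on $B_r$;
\item[(ii)] the preimage under $J$ of a compact subset of $\{I\in\ell^1\,|\,\sum_nI_n<r^2\}$ is compact;
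\item[(iii)] the maps $g_\theta$ define an action of the compact group $\Theta:=(\R/2\pi\Z)^\Z$ on $B_r$ by canonical transformations,
and the conclusion of {\rm(G)} holds at every point.
\end{itemize}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:torus}]
(i) If $\theta\in(2\pi\Z)^\Z$ has finite support, then $g_\theta=\Id$ on $B_\delta$ by (A3). By (G) the same holds near zero for every bounded
$\theta\in(2\pi\Z)^\Z$. In particular, the flow of $\sum_nJ_n$ is $2\pi$-periodic near zero. So is the flow of $\|z\|^2$, and the two flows commute.
Hence the flow $\phi_F^t$ of $F:=\sum_nJ_n-\|z\|^2$ is $2\pi$-periodic near zero. By (A1), $F=O(\|z\|^3)$, so $d_0\phi_F^t=\Id$.
Bochner's average $\frac1{2\pi}\int_0^{2\pi}\phi_F^t\,dt$ is therefore injective near zero. It is also constant on orbits.
Thus $X_F=0$ near zero, and $F\equiv0$ by analyticity.

(ii) Let $J(z^j)\to I$ in $\ell^1$ with $\sum_nI_n<r^2$. By (i), $\|z^j\|^2\to\sum_nI_n$, so a subsequence has a weak limit $z\in B_r$.
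By (A4), $J(z)=I$. By (i) again, $\|z^j\|\to\|z\|$, and the convergence is strong.

(iii) By (ii) the level sets of $J$ are compact. So the flows are complete and (G) applies everywhere.
The maps $g_\theta$ are canonical and analytic on $B_r$, and $g_{\theta+\theta'}=g_\theta\circ g_{\theta'}$.
For bounded $\theta\in(2\pi\Z)^\Z$, the identity $g_\theta=\Id$ extends by analyticity from a neighborhood of zero to $B_r$.
\end{proof}

\begin{Lem}\label{lem:liouville}
There is a real analytic vector field $Z$ on $B_r$ with
\[
Z(z)=z+O(\|z\|^2),\qquad L_Z\omega=2\omega,\qquad dJ_n(Z)=2J_n\quad\forall n\in\Z .
\]
It is invariant under every unitary operator $\tau$ with $J\circ\tau=J$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:liouville}]
The one form $\alpha_z(v):=\omega(z,v)$ satisfies $d\alpha=2\omega$. We average it with respect to the Haar measure of $\Theta$:
\[
\tilde\alpha_z(v):=\int_\Theta(g_\theta^*\alpha)_z(v)\,d\theta=\int_\Theta\omega\big(g_\theta(z),d_zg_\theta(v)\big)\,d\theta .
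\]
By (G) and Cauchy's formula, on a complex ball around any given point the integrand is continuous in $\theta$, holomorphic in $z$, and bounded by $C\|v\|$.
So $\tilde\alpha$ is a real analytic one form, and we may differentiate under the integral to get $d\tilde\alpha=2\omega$.
Define $Z$ by $\omega(Z,\cdot)=\tilde\alpha$. Then $L_Z\omega=2\omega$. Since $g_\theta(0)=0$ and $d_0g_\theta$ is canonical, $Z(z)=z+O(\|z\|^2)$.
The form $\tilde\alpha$ is $\Theta$-invariant, so Cartan's formula gives
\[
0=L_{X_{J_n}}\tilde\alpha=d\big(\omega(Z,X_{J_n})\big)+2\,dJ_n=d\big(2J_n-dJ_n(Z)\big).
\]
The function $2J_n-dJ_n(Z)$ vanishes at zero, and hence everywhere. Finally, $\tau$ preserves $\alpha$ and commutes with each $g_\theta$, so it preserves $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:abstract}]
Let $\phi^t$ be the flow of $Z$. By Lemma \ref{lem:liouville} and Lemma \ref{lem:torus} (i),
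\begin{equation}\label{eq:scaling}
J\circ\phi^t=e^{2t}J,\qquad\|\phi^t(z)\|=e^t\|z\|,\qquad(\phi^t)^*\omega=e^{2t}\omega .
\end{equation}
By Lemma \ref{lem:torus} (ii), a trajectory stays in a compact set during any compact time interval on which $e^t\|z\|<r$.
So $\phi^t(z)$ exists whenever $e^t\|z\|<r$. For finite $r'\le r$ and $t\ge0$, the map $\phi^{-t}$ is thus a real analytic diffeomorphism of $B_{r'}$
onto $B_{e^{-t}r'}$.

For $z$ in a small complex ball around zero, $y(t):=e^t\phi^{-t}(z)$ satisfies $\|\p_ty\|\le Ce^{-t}\|y\|^2$. Hence the limit
\begin{equation}\label{eq:Phi}
\Phi(z):=\lim_{t\to+\infty}e^t\phi^{-t}(z)
\end{equation}
exists uniformly on a smaller complex ball. There it is holomorphic, and $\Phi(z)=z+O(\|z\|^2)$. Every backward trajectory in $B_r$ enters this ball.
So \eqref{eq:Phi} defines an analytic map on $B_r$, with
\begin{equation}\label{eq:conjugacy}
\Phi=e^t\,\Phi\circ\phi^{-t}\qquad\forall t\ge0 .
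\end{equation}
By \eqref{eq:scaling}, the maps $e^t\phi^{-t}$ preserve $\omega$ and the norm. They also commute with $\tau$. All three properties pass to $\Phi$.
By (A1) and \eqref{eq:scaling},
\[
|\Phi(z)_n|^2=\lim_{t\to+\infty}e^{2t}\big(J_n(\phi^{-t}(z))+O(e^{-3t})\big)=J_n(z).
\]
As $\Phi$ is a local diffeomorphism at zero and preserves the norm, it maps every sufficiently small ball $B_\varepsilon$ diffeomorphically onto itself.
By \eqref{eq:conjugacy} with $t$ large, it maps $B_{r'}$ diffeomorphically onto itself for every finite $r'\le r$. This proves the Theorem.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof1}

\begin{proof}[Proof of Theorem \ref{th:main}]
Identify $L^2$ with $\ell^2$, and let $J$ be the map of Proposition \ref{prop:actions}. By Lemma \ref{lem:periodic}, $X_{J_n}$ preserves $\Delta$ on all of
$B_\pi$. It therefore preserves the mass and each $J_k$, which is (A2). The assumptions (A1), (A3), and (A4) hold by Lemma \ref{lem:ell1},
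Lemma \ref{lem:periodic}, and Proposition \ref{prop:actions}. Theorem \ref{th:abstract} with $r=\pi$ provides a map $\Phi$ satisfying (NF1).

The translations $\tau_yu=u(\cdot+y)$ preserve $J$ near zero, and by analyticity on $B_\pi$. Hence $\Phi(\tau_yu)=\tau_y\Phi(u)$.
A function $u\in L^2$ lies in $H^k$ if and only if the curve $y\mapsto\tau_yu\in L^2$ is of class $C^k$. So $\Phi$ maps $B_\pi\cap H^k$ into $H^k$.
By the chain rule, $\p_x^k\Phi(u)$ is a finite linear combination of the terms
\[
d_u^l\Phi\big(\p_x^{j_1}u,\dots,\p_x^{j_l}u\big),\qquad j_1+\dots+j_l=k .
\]
Each term is a real analytic map $B_\pi\cap H^k\to L^2$. Hence $\Phi:B_\pi\cap H^k\to H^k$ is real analytic.
The same argument applies to $\Phi^{-1}$, and (NF2) follows.

In the coordinates $z=\Phi(u)$, the flow of $J_n=|z_n|^2$ rotates $z_n$ and fixes the other coordinates. It preserves $\Delta$.
Since $S_t$ preserves $\Delta$, it preserves $J_n$. For smooth $u$ this gives
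$d\mathcal H_{NLS}(X_{J_n})=-dJ_n(X_{\mathcal H_{NLS}})=0$, and by (NF2) the identity $d\mathcal H_{NLS}(X_{J_n})=0$ extends to $B_\pi\cap H^1$.
So $\Delta$ and $\mathcal H_{NLS}$ are invariant under rotations of finitely many coordinates, and by continuity under all of $\Theta$. This is (NF3).

Finally, let $\pi<a<r$, and define $\vartheta\in(0,\pi/2)$ and $\kappa$ by $\cos\vartheta=\pi/a$ and $\kappa=2a^2\sin2\vartheta$.
The Akhmediev breather (\cite{AK}; see also \cite{GSa})
\[
u(t,x)=ae^{2ia^2t}\,\frac{\cosh(\kappa t+2i\vartheta)+\sin\vartheta\cos2\pi x}{\cosh\kappa t-\sin\vartheta\cos2\pi x}
\]
is a smooth solution of norm $a$. Its modulus is not constant at $t=0$ and tends to $a$ as $|t|\to\infty$, so it is not almost periodic.
If (NF1)--(NF3) held on $B_r$, each coordinate $z_n$ of a smooth solution would rotate with constant frequency, and the solution would be almost periodic.
\end{proof}

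\begin{proof}[Proof of Corollary \ref{coro:main}]
(i) The torus is connected, and its preimage is isospectral by (NF3). Conversely, each $J_n$ is locally constant on $\iso(u)$ by
Proposition \ref{prop:actions}, and so it is constant on $\iso_o(u)$.

(ii) The flow $\tilde S_t:=\Phi\circ S_t\circ\Phi^{-1}$ is canonical and preserves each $|z_n|^2$. Hence it commutes with the rotations of the coordinates.
If $z_n\ne0$, then $t\mapsto\tilde S_t(z)_n/z_n$ is a continuous character of $\R$. Thus $\tilde S_t(z)_n=e^{-i\omega_n(z)t}z_n$ with $\omega_n(z)\in\R$.
Such a curve is almost periodic in $\h^k$, and (ii) follows from (NF2).

(iii) The torus in (i) is compact in $\h^k$. The $\h^k$-distance from a point $z$ to it depends only on $(|z_n|)_{n\in\Z}$, so it is conserved by
$\tilde S_t$. Now use (NF2).

(iv) On $\{z_n\ne0\}$ the frequency $\omega_n$ is continuous, since the flow is jointly continuous. It is then differentiable, since $\tilde S_1$ is.
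If no coordinate of $z$ vanishes, then
\[
\big(d_z\tilde S_t(v)\big)_n=e^{-i\omega_nt}\big(v_n-itz_n\,d_z\omega_n(v)\big).
\]
Comparing with $t=1$, we get $\|d_z\tilde S_t\|\le1+|t|\big(1+\|d_z\tilde S_1\|\big)$. By density this holds for all $z\in B_\pi$.
Since $d\Phi^{-1}$ is bounded on the compact torus, (iv) follows.
\end{proof}

\section{Proof of Theorem \ref{th:lyapunov}}\label{sec:proof2}
From now on $u\in L^2$ is arbitrary. Define
\[
\beta_*(u):=\max4|\im\langle\tilde u,w\rangle|,
\]
where the maximum is taken over all $\tilde u\in\iso(u)$ and all null eigenfunctions $\psi$ of $\tilde u$ that belong to a non-real multiple eigenvalue,
and $w$ is given by \eqref{eq:defs}. If there is no such eigenvalue, put $\beta_*(u):=0$. The maximum is attained, because $\iso(u)$ is compact,
there are finitely many such eigenvalues, and we may take $|\psi(0)|=1$. By Proposition \ref{prop:fenchel},
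\begin{equation}\label{eq:betastar}
\beta_*(u)\le\beta(\|u\|^2),
\end{equation}
and if the two sides are equal and positive, then $\iso(u)$ contains a plane wave.

The matrix $V$ of the Lax pair is not defined pointwise for solutions in $L^2$. We therefore construct its propagator as a limit.

\begin{Lem}\label{lem:propagator}
Let $u_j\to u$ in $L^2$ with $u_j$ smooth. After passing to a subsequence, there are entire functions $W_j(\cdot,t)$ and $W(\cdot,t)$, $t\in\Z$,
with values in $SL_2(\C)$, so that $W_j(\cdot,t)\to W(\cdot,t)$ locally uniformly and
\begin{equation}\label{eq:conjugation}
\mathcal M(\lambda,S_tu_j)=W_j(\lambda,t)\,\mathcal M(\lambda,u_j)\,W_j(\lambda,t)^{-1}.
\end{equation}
If $N(\lambda_0,u)=0$, then $|W(\lambda_0,t)|\le C(1+|t|)e^{\beta_*(u)|t|/2}$ for all $t\in\Z$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:propagator}]
For $t\in\R$ let $W_j$ solve $\p_tW_j=V|_{x=0}W_j$, $W_j(\lambda,0)=\Id$, along the smooth solution $S_tu_j$. Then \eqref{eq:conjugation} holds, and for
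$e\ne0$ the function $\psi_j(x,t):=M(x,\lambda,S_tu_j)W_j(\lambda,t)e$ solves both equations of the Lax pair.
Let $\rho_j,\nu_j,w_j$ be given by \eqref{eq:defs}, with $\lambda=\xi+i\eta$. The Hermitian part of $V$ is $4\xi\eta\sigma_3+2i\eta Q$.
So the function $h_j(t):=\int_0^1\log\rho_j\,dx$ satisfies
\begin{equation}\label{eq:drift}
\p_th_j=8\xi\eta\int_0^1\nu_j\,dx-4\im\langle S_tu_j,w_j\rangle .
\end{equation}
In particular, $|\p_th_j|\le8|\xi\eta|+4|\eta|\|u_j\|$. Since $|\p_x\log\rho_j|\le2|\eta|$,
\begin{equation}\label{eq:logs}
\Big|\log\frac{|W_j(\lambda,t)e|}{|W_j(\lambda,t')e|}\Big|\le2|\eta|+\tfrac12|h_j(t)-h_j(t')| .
\end{equation}
As $e$ is arbitrary, $W_j(\lambda,t)W_j(\lambda,t')^{-1}$ is bounded uniformly in $j$ when $\lambda$ and $t-t'$ are bounded.
Montel's theorem and a diagonal argument yield $W$. For real $\lambda$ the matrix $W$ is unitary.

It remains to consider a non-real $\lambda_0$ with $N(\lambda_0,u)=0$. Then $\mathcal M(\lambda_0,u)=\pm\Id$, and $\lambda_0$ is a multiple zero of
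$\det N=1-f^2$. Take $\lambda=\lambda_0$ and let $e$ be a unit eigenvector of $\dot{\mathcal M}(\lambda_0,u)$. Fix $t\in\R$.
By \eqref{eq:conjugation}, any limit point $\tilde W$ of the sequence $W_j(\cdot,t)$ conjugates $\mathcal M(\cdot,u)$ to $\mathcal M(\cdot,S_tu)$. Hence
\[
\mathcal M(\lambda_0,S_tu)=\pm\Id,\qquad
\dot{\mathcal M}(\lambda_0,S_tu)=\tilde W(\lambda_0)\dot{\mathcal M}(\lambda_0,u)\tilde W(\lambda_0)^{-1}.
\]
By Lemma \ref{lem:null}, every limit point of $\psi_j(\cdot,t)$ is a null eigenfunction of $S_tu\in\iso(u)$.
For such a function $\int_0^1\nu\,dx=0$, so \eqref{eq:drift} gives $\limsup_j|\p_th_j(t)|\le\beta_*(u)$.
Put $r_t:=|W(\lambda_0,t)e|$. By \eqref{eq:logs} and Fatou's lemma for the bounded functions $|\p_th_j|$,
\[
\big|\log(r_t/r_{t'})\big|\le2|\im\lambda_0|+\tfrac12\beta_*(u)|t-t'|\qquad\forall t,t'\in\Z .
\]
For each $t\in\Z$ choose an orthonormal basis of $\C^2$ with first vector $W(\lambda_0,t)e/r_t$.
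In these bases $W(\lambda_0,t+1)W(\lambda_0,t)^{-1}$ is upper triangular and uniformly bounded, and its diagonal entries have the moduli
$(r_{t+1}/r_t)^{\pm1}$. For $t>0$ the product $W(\lambda_0,t)$ therefore has diagonal entries of moduli $r_t^{\pm1}$, and its off-diagonal entry is bounded by
\[
C\sum_{l=0}^{t-1}\frac{r_t}{r_{l+1}}\,\frac{r_0}{r_l}\le C't\,e^{\beta_*(u)t/2}.
\]
For $t<0$ one multiplies the inverse matrices in the same way.
\end{proof}

For $v\in L^2$ denote by $\delta_vN$ and $\delta_v\Delta$ the entire functions $\lambda\mapsto d_uN(\lambda,\cdot)v$ and
$\lambda\mapsto d_u\Delta(\lambda,\cdot)v$. The order of a matrix function at a point is the least order of vanishing of its entries.
We call $v$ {\em divisible} if at every point of $\C$ the order of $\delta_vN$ is at least that of $N(\cdot,u)$.

\begin{Lem}\label{lem:jets}
If $v$ is not divisible, there is $c>0$ so that
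\[
\|d_uS_t(v)\|\ge c\,(1+|t|)^{-2}e^{-\beta_*(u)|t|}\qquad\forall t\in\Z .
\]
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:jets}]
Suppose that at $\lambda_0$ the function $N(\cdot,u)$ has order $k$ and $\delta_vN$ has order $l<k$. Choose smooth $u_j=u+v/j+o(1/j)$ and apply
Lemma \ref{lem:propagator}. The function $N(\cdot,S_tu)=WN(\cdot,u)W^{-1}$ also has order $k$ at $\lambda_0$.
Multiply the traceless part of \eqref{eq:conjugation} by $j$, reduce it modulo $(\lambda-\lambda_0)^k$, and let $j\to\infty$.
With $v(t):=d_uS_t(v)$ we obtain
\[
d_{S_tu}N(\lambda,\cdot)\,v(t)\equiv W(\lambda,t)\,\delta_vN(\lambda)\,W(\lambda,t)^{-1}\mod(\lambda-\lambda_0)^k .
\]
Let $D_t$ be the $l$-th Taylor coefficient of the left side at $\lambda_0$. Then $D_0\ne0$ and $D_t=W(\lambda_0,t)D_0W(\lambda_0,t)^{-1}$.
Since $\iso(u)$ is compact, $|D_t|\le C\|v(t)\|$. A matrix in $SL_2(\C)$ has the same norm as its inverse, so
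$|D_0|\le C|W(\lambda_0,t)|^2\|v(t)\|$. The claim now follows from the bound in Lemma \ref{lem:propagator}.
\end{proof}

\begin{Lem}\label{lem:completeness}
If $v$ is divisible and $\delta_v\Delta\equiv0$, then $v$ lies in the closed real linear span of the vectors $X_{\Delta(\lambda,\cdot)}(u)$, $\lambda\in\R$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:completeness}]
A vector $v'$ is $\omega$-orthogonal to this span if and only if $\delta_{v'}\Delta\equiv0$. It suffices to show that $\omega(v,v')=0$ for every such $v'$.

Near any point $\lambda_0$ write $N=(\lambda-\lambda_0)^kN_0$ and $\delta_vN=(\lambda-\lambda_0)^kN_1$, where $N_0,N_1$ are holomorphic and
$N_0(\lambda_0)\ne0$. Differentiating $\tr N^2=2(f^2-1)$ in the direction $v$, we get $\tr(N_0N_1)=0$.
For any traceless $N_0\ne0$, the map $Y\mapsto[Y,N_0]$ on traceless matrices has rank two, and its range is the orthogonal complement of $N_0$ for the
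trace form. Since the rank is constant, near $\lambda_0$ there is a holomorphic traceless $Y_0$ with $[Y_0,N_0]=N_1$.
This means that $[Y_0,\mathcal M]=d_u\mathcal M(v)$. Then
\[
Y(x):=d_uM(x)(v)\,M(x)^{-1}+M(x)Y_0M(x)^{-1}
\]
is traceless and holomorphic in $\lambda$ near $\lambda_0$, and it satisfies
\begin{equation}\label{eq:Y}
\p_xY=[U,Y]+Q(v),\qquad Y(1)=Y(0).
\end{equation}
Where $N(\lambda)\ne0$, two traceless solutions of \eqref{eq:Y} differ by a multiple of $N(x)$. By \eqref{eq:variation} and $\delta_{v'}\Delta\equiv0$,
the integral
\[
\Omega(\lambda):=\int_0^1\tr\big(Y\,Q(v')\big)dx=\int_0^1\big(Y_{21}v'-Y_{12}\overline{v'}\big)dx
\]
does not depend on the choice of the solution there. The local definitions thus fit together to an entire function $\Omega$.

Let $|\lambda|\to\infty$ within $\Pi:=\{\dist(\lambda,\pi\Z)\ge\pi/4\}$. By Lemma \ref{lem:counting} (ii), $N_{11}(\lambda)\ne0$ for large $\lambda\in\Pi$,
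so we may normalize $Y$ by $Y_{11}(0)=0$. Then \eqref{eq:Y} gives $Y_{11}(x)=\int_0^x(uY_{21}+\bar uY_{12})$ and, for $y:=(Y_{12},Y_{21})$,
\[
(\lambda+\mathcal D+\mathcal K)y=y_0:=\tfrac1{2i}(v,\bar v),\qquad\mathcal D:=\tfrac1{2i}\sigma_3\p_x,\qquad
\mathcal Ky:=(-iuY_{11},\,i\bar uY_{11}).
\]
On periodic functions, $\mathcal D$ is selfadjoint with spectrum $\pi\Z$. The operator $\mathcal K$ is Hilbert-Schmidt on $L^2\times L^2$.
On $\Pi$ the resolvent $(\lambda+\mathcal D)^{-1}$ is uniformly bounded and tends to zero strongly, so $(\lambda+\mathcal D)^{-1}\mathcal K\to0$ in norm. Hence
\[
y=\big(1+(\lambda+\mathcal D)^{-1}\mathcal K\big)^{-1}(\lambda+\mathcal D)^{-1}y_0\to0 .
\]
The set $\Pi$ contains the circles $|\lambda|=(n+\frac12)\pi$, so $\Omega\equiv0$ by the maximum principle.
Along the imaginary axis the same formula gives $\lambda y\to y_0$. Therefore
\[
0=\lim\lambda\,\Omega(\lambda)=\frac1{2i}\int_0^1\big(\bar vv'-v\overline{v'}\big)dx=\frac12\,\omega(v,v').\qedhere
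\]
\end{proof}

\begin{Prop}\label{prop:growth}
Let $K\subseteq L^2$ be compact and invariant under the flow. Then
\[
\limsup_{|t|\to\infty}\frac1{|t|}\log\max_{u\in K}\|d_uS_t\|\le\sup_{u\in K}\beta_*(u).
\]
\end{Prop}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
An invertible canonical linear map has the same norm as its inverse, and $\|d_uS_t\|$ is bounded on $K$ for $|t|\le1$.
So it suffices to consider positive integers $t$. We apply Theorem \ref{th:ergodic} to $S=S_1$ and $\mathcal A(u)=d_uS_1$.
If the claim fails, there is an ergodic measure $\mu$ with $\Lambda_\mu>\sup_K\beta_*\ge0$.
By Lemma \ref{lem:compact} in the Appendix, Theorem \ref{th:ergodic} (ii) applies. Choose $u\in K$ for which its conclusion holds,
and let $v\in\mathcal E(u)\setminus\{0\}$. Then $v(t):=d_uS_t(v)$ satisfies
\[
\|v(t)\|=e^{-\Lambda_\mu|t|+o(|t|)}\qquad\text{as }t\to-\infty,\ t\in\Z .
\]
By Lemma \ref{lem:jets}, $v$ is divisible. As $\Delta$ is conserved, $\delta_v\Delta(\lambda)=d_{S_tu}\Delta(\lambda,\cdot)\,v(t)$ for all $t$.
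Letting $t\to-\infty$, we get $\delta_v\Delta\equiv0$. By Lemma \ref{lem:completeness}, $v$ lies in the closed span of the vectors
$X_{\Delta(\lambda,\cdot)}(u)$. But $S_t$ is canonical and preserves $\Delta$, so
\[
d_uS_t\big(X_{\Delta(\lambda,\cdot)}(u)\big)=X_{\Delta(\lambda,\cdot)}(S_tu),
\]
which is bounded in $t$. These vectors therefore belong to the closed subspace $\mathcal F(u)$.
Hence $v\in\mathcal E(u)\cap\mathcal F(u)=\{0\}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lyapunov}]
Proposition \ref{prop:growth}, applied to $\iso(u)$, gives $\Lambda(u)\le\beta_*(u)$. Item (i) then follows from \eqref{eq:betastar} and its case of equality.
For (ii), let $K'$ be the closed convex hull of $K$. By \eqref{eq:saturation}, $\iso(K')$ is a compact invariant set, and the mass is at most $m$ on it.
Since $\beta$ is nondecreasing, Proposition \ref{prop:growth} and \eqref{eq:betastar} give $\|d_uS_t\|\le Ce^{(\beta(m)+\varepsilon)|t|}$ for $u\in K'$.
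Integrating along the segment between two points of $K$ completes the proof.
\end{proof}

\section{Appendix: An auxiliary result}
Here we verify the compactness hypothesis used in the proof of Proposition \ref{prop:growth}.

\begin{Lem}\label{lem:compact}
For $u\in L^2$ of mass $m$, the real linear operator $d_uS_1-e^{i(\p_x^2+4m)}$ is compact on $L^2$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:compact}]
The operator depends norm continuously on $u$, so we may assume that the solution $u(t)$ is smooth. The linearized equation is
\[
\p_tv=i(\p_x^2+4m)v+4i(|u|^2-m)v+2iu^2\bar v .
\]
For $y(t):=e^{-it(\p_x^2+4m)}v(t)$ it takes the form $\p_ty=\mathcal B(t)y$, where $\mathcal B(t)$ is bounded and strongly continuous.

We claim that $\mathcal C(t):=\int_0^t\mathcal B(t')\,dt'$ is compact for $0\le t\le1$. By uniform approximation, we may replace each of the two
coefficients by a single term $a(t)e^{2\pi ikx}$ with $a$ continuous. For the first coefficient $k\ne0$, since $|u|^2-m$ has mean zero.
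The first term then contributes a weighted shift $e^{2\pi inx}\mapsto c_ne^{2\pi i(n+k)x}$, and the second an antilinear map
$e^{2\pi inx}\mapsto c_n'e^{2\pi i(k-n)x}$. The weights are oscillatory integrals of $a$ with the frequencies
$4\pi^2((n+k)^2-n^2)$ and $4\pi^2((k-n)^2+n^2)-8m$. By the Riemann-Lebesgue lemma they tend to zero as $|n|\to\infty$. This proves the claim.

An integration by parts gives
\[
y(1)-y(0)=\mathcal C(1)y(1)-\int_0^1\mathcal C(t)\mathcal B(t)y(t)\,dt .
\]
If a sequence of initial data $y(0)$ tends weakly to zero, then the right side tends to zero in norm, by the claim and dominated convergence.
Hence the map $y(0)\mapsto y(1)-y(0)$ is compact.
\end{proof}

\end{document}
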